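# Truncations and rational quotients of the universal $\mathcal W_\infty$-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Kac determinant of the universal two-parameter vertex algebra $\mathcal W(c,\lambda)$ in every weight. It follows that the $Y$-algebras account for all its truncation curves. We also prove that a simple quotient of $\mathcal W(c,\lambda)$ is rational, or $C_2$-cofinite, only if it is a minimal series principal $W$-algebra of type $A$. The main tool is the MacMahon module of Feigin, Jimbo, Miwa and Mukhin.

## 1. Introduction

Linshaw [L] constructed a vertex algebra $\mathcal W(c,\lambda)$ over $\mathbb C[c,\lambda]$ that is freely generated by one field in each weight $2,3,4,\dots$. It is generated by a Virasoro field $L$ of central charge $c$ and a primary field $W^3$ with $W^3_{(5)}W^3=c/3$. Let $\det_n$ be the determinant of its invariant form in weight $n$. For $(c,\lambda)\in\mathbb C^2$, let $V(c,\lambda)$ be its simple quotient.

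We use parameters $h_1+h_2+h_3=0$ and $\kappa$, with
$$c=\frac{\prod_i(\kappa-h_i)}{h_1h_2h_3},\qquad \lambda=\frac{h_1h_2h_3}{\prod_i(\kappa-2h_i)}.\tag{1}$$
Call $(c,\lambda)$ *exceptional* if $\lambda=0$ or $4(c-1)\lambda=1$, and *ordinary* otherwise. The numbers $\kappa/h_i$ are the roots of $t^3-E_1t^2-E_3$, where $E_1+E_3=c+1$ and $4E_1+E_3=8+1/\lambda$. So ordinary points correspond to the $(h,\kappa)$ with $h_i\ne0$ and $\kappa\ne0,2h_i$, up to scaling and permutation.

For $\mathbf n\in\mathbb Z^3$ put $h(\mathbf n)=\sum n_ih_i$. For $\mathbf n=(n_1,n_2,0)\neq0$ with $n_1\ge n_2\ge0$, let $C_{\mathbf n}$ be the closure of the set of ordinary points with $\kappa=h(\mathbf n)$. Let $P_{\mathbf n}$ be its irreducible equation. The set $C_{(2,0,0)}$ is empty, and we put $P_{(2,0,0)}=1$.

### Known results and open questions

* For $N\ge3$ and generic $k$, the algebra $\mathcal W^k(\mathfrak{sl}_N)$ is a quotient of $\mathcal W(c,\lambda)$ at $\kappa=Nh_3$, $k+N=-h_2/h_1$. Also $V(0,\lambda)=\mathbb C$, and $V(-2,\lambda)$ does not depend on $\lambda$ [L].
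* Creutzig and Linshaw [CL] proved that the simple one-parameter quotients along the curves $C_{\mathbf n}$ are the Gaiotto–Rapčák $Y$-algebras with one label zero, without their Heisenberg factor.
* Procházka [P1] computed the Kac determinant up to weight $8$. That its zeros are always of the form $\kappa=h(\mathbf n)$ is a prediction from physics [P2, PR].
* Arakawa [A] proved that $\mathcal W_k(\mathfrak{sl}_N)$ is rational and $C_2$-cofinite when $k+N=p/q$ with coprime $p,q\ge N$.

Two converse statements are recorded as open in the introduction of [CKL]. The first is that the $Y$-algebras are all the simple, strongly finitely generated one-parameter quotients. The second, already asked in [L], is that Arakawa's algebras are all the strongly rational quotients. We prove both.

### Results

A *plane partition* is a finite order ideal of $\mathbb Z_{\ge0}^3$. Let $\xi_1,\xi_2,\xi_3$ be the standard basis and $\delta=\xi_1+\xi_2+\xi_3$.

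**Theorem A.** *Up to a nonzero constant, $\det_n=\prod_{\mathbf n}P_{\mathbf n}^{m_{\mathbf n}(n)}$, where*
$$\sum_n m_{\mathbf n}(n)q^n=\prod_{k\ge1}(1-q^k)\sum_{\Lambda}\big|\Lambda\cap(\mathbf n+\mathbb Z\delta)\big|\,q^{|\Lambda|}$$
*and $\Lambda$ runs over plane partitions. Thus $\mathcal W(c,\lambda)$ is simple if and only if $(c,\lambda)$ lies on no $C_{\mathbf n}$. The $Y$-algebras are its only simple, strongly finitely generated one-parameter quotients.*

For example, $\det_4\propto c^4(c+2)\big(\lambda(5c+22)-8\big)$.

**Theorem B.** *For every $(c,\lambda)\in\mathbb C^2$ the following conditions on $V=V(c,\lambda)$ are equivalent.*

1. *The Zhu algebra of $V$ is finite-dimensional.*
2. *$V$ is $C_2$-cofinite.*
3. *$V$ is rational.*
4. *$V=\mathbb C$, or $V\cong\mathcal W_k(\mathfrak{sl}_N)$ with $N\ge3$ and $k+N=p/q$ for coprime $p,q\ge N$.*

Condition 4 implies 2 and 3 by [A], and each of these implies 1 by [Z, DLM]. The new implication is $1\Rightarrow4$. Condition 1 allows only finitely many lowest conformal weights of $\mathbb Z_{\ge0}$-graded modules, and we will usually refute it by producing infinitely many.

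In related recent work, Adamović, Dai and Sun [ADS] classify the quasi-lisse simple affine vertex algebras, and Beem and Kulkarni [BK] compute the vacuum determinant of $\mathcal W_3$. The equivalence of 2 and 3 is not formal: it fails for a principal $W$-algebra of type $D_4$ [AV].

### Method

In [FJMM] the number of tensor factors of a Fock module is replaced by a free level. The resulting module has a basis of plane partitions, and the level enters only through one linear factor for each box. This gives Theorem A when $h_1/h_2\notin\mathbb Q$.

The rational quotients occur at $h_1/h_2\in\mathbb Q$, where that basis degenerates. There we attach infinite layers of boxes, in the spirit of the boundary conditions of [FJMM]. We prove that this produces infinitely many modules of the *simple* quotient. The hardest case uses a positivity argument.

## 2. A pairing and its expansions

Assume all $h_i\ne0$ and put $\varphi(u)=\prod_i\frac{u+h_i}{u-h_i}$. Then $\varphi(u)\varphi(-u)=1$ and $\varphi(0)=-1$. Call $h$ *generic* if $h_1/h_2\notin\mathbb Q$. We write $\operatorname{Res}$ for the coefficient of $u^{-1}$ in the expansion at infinity.

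Let $\mathsf E_n=\mathbb C[z_1,\dots,z_n]$ and $\mathsf E=\bigoplus_{n\ge0}\mathsf E_n$. For $\psi\in\mathbb C((u^{-1}))$ and a polynomial $g$, define $f^\psi[g]:\mathsf E_n\to\mathsf E_{n-1}$ by
$$f^\psi[g]x=\sum_{i=1}^n\operatorname{Res}\ g(u)\psi(u)\prod_{l<i}\varphi(u-z_l)\;x(z_1,\dots,z_{i-1},u,z_i,\dots,z_{n-1}).$$
Define a pairing on $\mathsf E_n$ by
$$\langle g_1(z_1)\cdots g_n(z_n),x\rangle_\psi=f^\psi[g_1]\cdots f^\psi[g_n]x .$$
It is polynomial in $h$ and in the coefficients of $\psi$. (Neguț [N] uses similar residue pairings to describe simple modules.) Let $R_\psi\subset\mathsf E$ be its right kernel. For polynomials $P,Q$ we have $f^{P\psi}[g]=f^\psi[Pg]$. Consequently,
$$\text{if }\psi=\psi'P/Q,\text{ then }R_\psi\text{ is stable under every }f^{\psi'}[Pg].\tag{2}$$

Suppose that operators $e[g],f[g]$, linear in $g$, an operator series $\Psi(u)$ and a vector $v$ satisfy
$$\begin{gathered}{}[f[g],e[g']]=\operatorname{Res}\,gg'\Psi,\qquad \Psi(u)e[g]=e[g(z)\varphi(u-z)]\Psi(u),\\ f[g]v=0,\qquad\Psi v=\psi v.\end{gathered}\tag{3}$$
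Write $e_j=e[z^j]$ and $f_j=f[z^j]$. For $x=\prod z_i^{j_i}$ put $x(e)=e_{j_n}\cdots e_{j_1}$ and $x(f)=f_{j_1}\cdots f_{j_n}$. Then $x\mapsto x(e)v$ intertwines $f^\psi[g]$ with $f[g]$. Hence $y(f)x(e)v=\langle y,x\rangle_\psi v$ for $x,y\in\mathsf E_n$.

### Tame posets

Let $\Pi$ be a poset with finite principal ideals, whose elements ("boxes") carry *contents* $h(\square)$. For a finite ideal $\Lambda$ put
$$\psi_\Lambda(u)=\psi(u)\prod_{\square\in\Lambda}\varphi(u-h(\square)).$$
Call $(\Pi,\psi)$ *tame* if, for every $\Lambda$, the addable and removable boxes have distinct contents, these contents are exactly the poles of the rational function $\psi_\Lambda$, and the poles are simple. Let $\rho(\Lambda,\square)$ be the residue of $\psi_\Lambda$ at the content of an addable box $\square$.

A *tableau* builds an ideal one box at a time. Its *word* is its sequence of contents. In a tame poset the word determines the tableau.

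**Lemma 1.** *If $(\Pi,\psi)$ is tame, then (3) is realized on a space with basis $|\Lambda\rangle$, with $v=|\emptyset\rangle$. The operators $e[g]$ and $f[g]$ add and remove a box $\square$, with coefficient $g(h(\square))$ times a nonzero constant. Write $x(e)v=\sum x_\Lambda|\Lambda\rangle$. Then $x\mapsto(x_\Lambda)$ is onto, and*
$$\langle y,x\rangle_\psi=\sum_\Lambda\omega_\Lambda\,y_\Lambda x_\Lambda ,$$
*where $\omega_\Lambda$ is a nonzero square times the product of the residues $\rho$ along any tableau of $\Lambda$.*

*Proof.* Fix a linear order $\prec$ extending that of $\Pi$. Put
$$E(\Lambda,\square)=\prod_{\square'\in\Lambda,\ \square'\succ\square}\varphi(h(\square)-h(\square')).$$
Each factor involves two incomparable boxes. These are both addable to some ideal, so tameness makes the factor finite and nonzero.

Use the constant $E$ for adding $\square$ to $\Lambda$, and $\rho/E$ for the reverse step. Let $\Psi$ act on $|\Lambda\rangle$ by $\psi_\Lambda$. For two addable boxes,
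$$E(\Lambda,\square)E(\Lambda+\square,\square')=\varphi(h(\square')-h(\square))\,E(\Lambda,\square')E(\Lambda+\square',\square).$$
This identity makes the off-diagonal entries of $[f[g],e[g']]$ vanish. The diagonal entry is the sum of the residues of $gg'\psi_\Lambda$, because $\varphi(0)=-1$. The other relations are clear.

The same identity shows that $\omega_{\Lambda+\square}=\omega_\Lambda\rho/E^2$, with $\omega_\emptyset=1$, is consistent. These weights make $e[g]$ and $f[g]$ adjoint. Finally, $x_\Lambda$ is a linear combination, with nonzero coefficients, of the values of $x$ at the words of $\Lambda$. This gives surjectivity. ∎

The next lemma gives additive versions of the MacMahon module of [FJMM] and of the minimal model modules of [FFJMM].

**Lemma 2.** *The following are tame, with contents given by the linear form $h$.*

(a) *$\Pi=\mathbb Z_{\ge0}^3$ and $\psi=1/u$, for generic $h$.*

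(b) *$\Pi=\Pi_N$ and $\psi=(u-Na)/u$. Here $h=(a,b,-p)$ with coprime positive integers $a,b$, $p=a+b$ and $1\le N\le b$. The poset $\Pi_N$ is the image of $\mathbb Z_{\ge0}^3$ in $\mathbb Z^3/\mathbb Z(-N,p-N,b-N)$, with $g\le g'$ if $g'-g\in\Pi_N$.*

*Disjoint unions of copies of (a), or of (b), are also tame for the product of the translated functions $\psi$, provided that the translations are distinct modulo $\sum\mathbb Zh_i$.*

*Proof.* In (b), each element of the ambient group has a unique representative $(i,j,k)$ with $0\le i<N$. It lies in $\Pi_N$ exactly when $j,k\ge0$. In both cases the fibres of $h$ on the ambient group are the cosets of $\mathbb Z\delta$.

Let $\Omega=\Pi\setminus\Lambda$. Multiplying the generating series of $\Pi$ by $\prod_i(1-t^{\xi_i})$ gives $1$ in (a) and $1-t^{N\xi_1}$ in (b). Hence the pole divisor of $\psi_\Lambda$ is the image under $h$ of $\prod_i(1-t^{\xi_i})\sum_{g\in\Omega}t^g$.

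In a given fibre, take $g\in\Omega$ with $g-\delta\notin\Omega$. Only the coefficient of $t^g$ can be nonzero. It equals $1-n_0+n_1$, where $n_0$ and $n_1$ count the vertices and edges of the graph on a subset of $\{1,2,3\}$ with

* a vertex $i$ when $g-\xi_i\in\Omega$;
* an edge $ij$ when $g-\xi_i-\xi_j\in\Omega$.

This number is positive only for the empty graph and the triangle, and then it is $1$. The empty graph means that $g$ is addable. The triangle means that $g-\delta$ is removable; it lies in $\Pi$ because $g-\delta+\xi_2$ and $g-\delta+\xi_3$ do. The last assertion is immediate. ∎

Suppose that $h$ is generic, and that $Q$ is monic with roots $v_1,\dots,v_s$ distinct modulo $\sum\mathbb Zh_i$. We obtain
$$\langle y,x\rangle_{P/Q}=\sum_\Lambda\omega_\Lambda\,y_\Lambda x_\Lambda\prod_{\square\in\Lambda}P(h(\square)).\tag{4}$$
Here $\Lambda$ runs over $s$-tuples of plane partitions, with contents translated by the $v_r$. The quantities $\omega_\Lambda,x_\Lambda,y_\Lambda$ do not depend on $P$.

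### Deformations

All of this works over $\mathbb C((\varepsilon))$, where $h^\varepsilon=(h_1,h_2+\varepsilon,h_3-\varepsilon)$ is generic. Put $\mathcal O=\mathbb C[[\varepsilon]]$. In a fixed degree only finitely many contents occur. By the Chinese remainder theorem, for each $\mathbf r\in\mathbb C^n$ there is a polynomial $1_{\mathbf r}$ over $\mathcal O$ that equals $1$ on the words reducing to $\mathbf r$ modulo $\varepsilon$, and $0$ on the other words.

**Lemma 3.** *Let $\psi'=(u-h(\mathbf n))/u$ and $\psi=\psi'P/Q$, and let $y^\varepsilon\in\mathsf E_n\otimes\mathcal O$ reduce to $y$. Expand $\langle y^\varepsilon,\cdot\rangle$ by (4), for $h^\varepsilon$ and $(u-h^\varepsilon(\mathbf n))/u$. Suppose that only plane partitions inside a set $Z$ occur, and that $P$ has no zero on $h(Z)$. Then $\langle y,R_\psi\rangle_{\psi'}=0$.*

*Proof.* Choose $g\in\mathcal O[z]$ with $gP=1$ at the finitely many relevant contents from $Z$. Multiplying $y^\varepsilon$ by $\prod_i g(z_i)P(z_i)$ does not change the expansion. At $\varepsilon=0$ this gives $\langle y,x\rangle_{\psi'}=\langle y\prod_i g(z_i)Q(z_i),x\rangle_\psi$. ∎

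## 3. The pairing describes $\mathcal W_\infty$

Put $G=-h_1h_2$ and $\kappa=Nh_3$. For a positive integer $N$, take free bosons with $[J_{i,m},J_{j,n}]=Gm\,\delta_{ij}\delta_{m,-n}$. With all products normally ordered, set
$$J=\sum_iJ_i,\qquad T=\sum_i\Big(\tfrac12J_i^2+h_3(i-1)\partial J_i\Big),$$
$$X=\sum_i\Big(\tfrac13J_i^3+h_3(i-1)J_i\partial J_i+h_3^2\tbinom{i-1}2\partial^2J_i\Big)+h_3\sum_{i<j}J_i\partial J_j .$$
In terms of the Miura transformation $\prod_i(J_i-h_3\partial)=\sum U_k(-h_3\partial)^{N-k}$, these are $U_1$, $U_1^2/2-U_2$ and $U_3-U_1U_2+U_1^3/3$. So they lie in $\mathcal H\otimes\mathcal W^k(\mathfrak{sl}_N)$, where $\mathcal H$ is generated by $J$ and $k+N=-h_2/h_1$. We write $J_{(n)}$ for the modes of $J$. Other modes $v_n$ are indexed so that they lower the degree by $n$.

Put $\tilde T=T-\frac{h_3}2(N-1)\partial J$ and
$$\tau=\tilde T-\frac{J^2}{2N},$$
$$w=X-\frac{h_3}2J\partial J-\frac{h_3(N-2)}2\partial T-\frac{2J\tilde T}N+\frac{2J^3}{3N^2}+\frac{h_3^2(N-1)(N-2)}{12}\partial^2J.$$
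With $\bar J_i=J_i-J/N$ and $s_i=N+1-2i$, these fields are
$$\begin{aligned}\tau&=\sum_i\Big(\tfrac12\bar J_i^2-\tfrac{h_3}2s_i\partial\bar J_i\Big),\\ w&=\sum_i\Big(\tfrac13\bar J_i^3-\tfrac{h_3}2s_i\bar J_i\partial\bar J_i+\tfrac{h_3^2}8s_i^2\partial^2\bar J_i\Big)+\tfrac{h_3}2\sum_{i<j}(\bar J_i\partial\bar J_j-\bar J_j\partial\bar J_i).\end{aligned}\tag{5}$$
Thus $\tau=GL$. The involution $J_i\mapsto-J_{N+1-i}$ negates $w$ and fixes the part of $\mathcal W^k(\mathfrak{sl}_N)$ of weight at most $2$. Hence $w$ is primary. Wick's theorem gives $w_{(5)}w=\gamma^2c/3$, where
$$\gamma^2=\frac{G^3}{2N\lambda},\quad c=(N-1)\Big(1-\frac{N(N+1)h_3^2}G\Big),\quad\frac1\lambda=(N-2)\Big(4-\frac{N(N+2)h_3^2}G\Big).$$
These values of $c$ and $\lambda$ agree with (1).

Now let $(G,h_3,N)$ be complex, with $GN\ne0$ and $\lambda$ finite. Put $\mathcal W=\mathcal H\otimes\mathcal W(c,\lambda)$, with $J$ of level $GN$. Define $T,X\in\mathcal W$ by the formulas above, taking $\tau=GL$ and $w=\gamma W^3$. Then $J,T,X$ generate $\mathcal W$. For integers $N\ge3$ and generic parameters, [L] gives a homomorphism from $\mathcal W$ to the free bosons that preserves $J,T,X$.

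We will use **interpolation**: an identity that is regular in the parameters, and holds generically for all large integers $N$, holds identically.

Assume $h_3\ne0$. Let $F_{\mathbf u}$ be the Fock module with lowest vector $|\mathbf u\rangle$ and $J_{i,0}=(i-1)h_3-u_i$. Put
$$D=-\frac1{2G}\Big(X_0-2h_3T_0+h_3\sum_{n>0}(n+1)J_{(-n)}J_{(n)}\Big).$$
Up to a constant,
$$D=\sum_i\big(D^{(i)}+u_i\deg^{(i)}\big)-\frac{h_3}G\sum_{i<j}\sum_{n>0}nJ_{j,-n}J_{i,n}.\tag{6}$$
Here $\deg^{(i)}$ is the degree in the $i$-th boson, and $D^{(i)}$ is the Laplace–Beltrami operator
$$D^{(i)}=-\frac1{2G}\Big(\sum_{m,n>0}(J_{i,-m-n}J_{i,m}J_{i,n}+J_{i,-m}J_{i,-n}J_{i,m+n})+h_3\sum_{n>0}(n-1)J_{i,-n}J_{i,n}\Big).$$

We use the Fock representation of the affine Yangian of $\mathfrak{gl}_1$ ([SV], [MO]; see [T] for the presentation) in the following form.

> The operators $e_j=(\operatorname{ad}D)^jJ_{(-1)}$ and $f_j=(-\operatorname{ad}D)^j(-h_3J_{(1)}/G)$ satisfy (3) on $F_{\mathbf u}$, with $v=|\mathbf u\rangle$ and $\psi=\prod_i\big(1-\frac{h_3}{u-u_i}\big)$. They also satisfy $f[g]\Psi(u)=\Psi(u)f[g(z)\varphi(u-z)]$.

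The coefficients of $\psi$ and the quantities $N$, $\pi_r=\sum u_i^r$ are polynomial functions of each other. So we may interpolate in the coefficients of $\psi$ as well.

**Proposition 4.** *Fix an ordinary point. For every series $\psi=1-\kappa u^{-1}+\cdots$ there is an irreducible graded $\mathcal W$-module $M(\psi)$, with one-dimensional lowest space $\mathbb C|\psi\rangle$, having the following properties.*

(a) *$\langle\psi|y(f)x(e)|\psi\rangle=\langle y,x\rangle_\psi$.*

(b) *For each monomial $U$ in the modes of $J,T,X$ there are $x_U,y_U\in\mathsf E$, polynomial in the coefficients of $\psi$, with $U|\psi\rangle=x_U(e)|\psi\rangle$ and $\langle\psi|U=\langle\psi|y_U(f)$. The same formulas hold in $F_{\mathbf u}$. In particular $M(\psi)\cong\mathsf E/R_\psi$.*

(c) *$M(1-\kappa/u)=\mathcal H\otimes V(c,\lambda)$.*

(d) *Let $\psi=\psi'\psi''$, where $\psi'=1-\kappa'u^{-1}+\cdots$ and $\kappa'\ne0,\kappa$. The eigenvalue of $L_0$ on $|\psi'(u-t)\psi''(u)\rangle$ is a polynomial of degree two in $t$.*

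*Proof.* We first work in $F_{\mathbf u}$. From (6),
$$e_1=-T_{-1},\qquad f_1=\frac{h_3}G\big(T_1+(\kappa-h_3)J_{(1)}\big).$$
Commutators with these operators produce every $J_{(n)}$ with $n\ne0$. For instance,
$$\frac{J_{(n)}}{nG}=(-h_3)^{-n}\,\frac{(\operatorname{ad}f_1)^{n-1}f_0}{n!}\qquad(n>0).\tag{7}$$
The definition of $D$ then yields $X_0$. Next,
$$[J_{(n)},X_0]=2GnT_n+\cdots,\qquad[T_n,X_0]=2GnX_n+\cdots.$$
The omitted terms involve only $J$ in the first formula, and only $J,T$ in the second. Their coefficients are polynomial in $N$. The lowest eigenvalues of $J_{(0)},T_0,X_0$ are polynomials in $N,\pi_1,\pi_2,\pi_3$.

So in bounded degree every mode is a universal polynomial in the $e_j$, the $f_j$, $D$ and the degree operator. The Yangian relations now give $x_U$ and $y_U$.

It follows that, for $v\in\mathcal W$, the eigenvalue $o_\psi(v)$ of $v_0$ on $|\mathbf u\rangle$ is polynomial in $\psi$. By interpolation, $o_\psi$ is a character of the Zhu algebra of $\mathcal W$ for every $\psi$. Let $M(\psi)$ be the corresponding irreducible module [Z]. Statements (a) and (b) are identities of matrix coefficients, so they interpolate.

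The vacuum has $u_i=(i-1)h_3$, which gives (c). The eigenvalue in (d) is $(\pi_2-\pi_1^2/N)/2G$ plus a constant. Its $t^2$ coefficient is $N'(N-N')/2GN$, where $N'=\kappa'/h_3$. ∎

Let $\mathcal A_N$ be the vertex algebra generated by $J,T,X$ inside the $N$ bosons.

**Lemma 5.** *$\mathcal A_N=\mathcal H\otimes\mathcal W^k(\mathfrak{sl}_N)$. If $h_1,h_2>0$, this algebra is simple.*

*Proof.* The part of polynomial degree $n$ of a vector of weight $n$ is a polynomial in the $J_{i,-1}$. On these leading parts, $X_{(1)}$ acts as $G\sum J_{i,-1}^2\,\partial/\partial J_{i,-1}$. Starting from $T$, we obtain every power sum as a leading part. The first $N$ power sums are differentially independent. So $\mathcal A_N$ has the full character of $\mathcal H\otimes\mathcal W^k(\mathfrak{sl}_N)$.

For simplicity we must show that $x(e)\mathbf 1=0$ for all $x\in R_\psi$, where $\psi=1-Nh_3/u$. We use induction on $N$, the case $N=1$ being clear.

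Put $\psi'=1-h_3/u$. Apply Lemma 3 with $\mathbf n=\xi_3$, $Z=\{(i,j,0)\}$ and $P=u-Nh_3$. Since $Nh_3<0$, it gives $R_\psi\subset R_{\psi'}$.

Take a counterexample $\zeta=x(e)\mathbf 1$ of least degree. All $f_j$ kill $\zeta$, and $\zeta\in\mathcal A_1\otimes\mathcal A_{N-1}$. By (6), $D$ never lowers the degree in the second factor. So the component of $\zeta$ in $\mathcal A_1\otimes\mathbf 1$ is the class of $x$ in $\mathsf E/R_{\psi'}$, which is zero.

Take the nonzero component of $\zeta$ of least degree in the second factor. This degree is positive. By (6) again, all operators $f[g]$ of the second factor kill this component. That contradicts the induction hypothesis. ∎

## 4. The exceptional curves

**Lemma 6.** (a) *For $N\ne0,2$, the algebra $\mathcal H\otimes V\big(N-1,\frac1{4(N-2)}\big)$ is the simple vertex algebra $\mathcal W_{1+\infty}$ of central charge $N$.*

(b) *For integers $m\ge1$, the algebra $V(-2m,0)$ consists of the $GL_m$-invariants in $m$ pairs of symplectic fermions. The algebra $V(2m,0)$ consists of the $GL_m$-invariants in $m$ pairs of free bosons.*

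*Proof.* (a) Take $h_3=0$ and $G=1$. For positive integers $N$, the boson–fermion correspondence identifies $J,T,X$ with the first three fields of $\mathcal W_{1+\infty}$, up to derivatives of lower fields. These fields generate $\mathcal W_{1+\infty}$. Their vacuum correlators are polynomial in $N$ and determine the simple quotient.

(b) Split the bosons into two groups, with $N=N'+N''$. Put $\mu=N'N''/N$ and $K=J''-N''J/N$, a field of level $G\mu$. Modulo terms containing $\tau'$ or $w'$, formula (5) gives
$$\begin{aligned}\tau&=\tau''+\frac{K^2}{2\mu}+\frac{h_3N}2\partial K,\\ w&=w''+\frac{2K\tau''}{N''}+\frac{h_3N'}2\partial\tau''+(N'-N'')\Big(\frac{K^3}{3\mu N'N''}+\frac{h_3K\partial K}{2\mu}+\frac{h_3^2N\partial^2K}{12}\Big).\end{aligned}\tag{8}$$
By interpolation, (8) computes the vacuum correlators for complex $N',N''$ whenever the first factor has central charge $0$.

Take $h_1=1$, $N'=1/h_3$ and $N''=m\ge3$, and let $h_3\to0$. Then $(c,\lambda)\to(-2m,0)$ and $\gamma^2\to3/2$. The fields (8) tend to $T+\partial J/2$ and $X+\partial T/2+\partial^2J/12$ in $\mathcal W_{1+\infty}$ of central charge $m$. With free fermions $\eta_i,\eta_i^*$, put $\chi_i^+=\partial\eta_i$ and $\chi_i^-=\eta_i^*$. The limits are
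$$L=\sum_i\chi_i^+\chi_i^-,\qquad w=\tfrac12\sum_i(\partial\chi_i^+\chi_i^--\chi_i^+\partial\chi_i^-).$$
The correlators are polynomial in $m$, so this holds for all $m\ge1$. Replacing the $\chi_i^\pm$ by bosons changes $m$ to $-m$ in Wick's theorem.

Modulo derivatives of bilinears, $w_{(1)}$ sends $\sum\chi_i^+\partial^k\chi_i^-$ to $-(k+3)\sum\chi_i^+\partial^{k+1}\chi_i^-$. By the first fundamental theorem of invariant theory, $L$ and $w$ generate all the invariants. The invariant form is nondegenerate on the invariants, so they form a simple algebra. ∎

For a positive integer $N$, the algebra in (a) is freely generated in weights $1,\dots,N$ inside $N$ bosons [FKRW]. For $N=-m<0$ it consists of the $GL_m$-invariants in $m$ $\beta\gamma$-systems [KR].

## 5. Proof of Theorem A

Fix a generic $h$ and an ordinary value $\kappa_0$, and work over $\mathbb C[[\kappa-\kappa_0]]$. The matrix coefficient identities of Proposition 4 hold over this ring. They identify the form on $\mathcal W_n$ with $\langle\cdot,\cdot\rangle_{1-\kappa/u}$, modulo kernels.

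By (4), the latter has rank equal to the number of plane partitions of $n$. By MacMahon's formula, this is also the rank of $\mathcal W_n$. So the determinant of $\mathcal W_n$ is a unit times
$$\prod_{|\Lambda|=n}\ \prod_{\square\in\Lambda}(h(\square)-\kappa).\tag{9}$$
It is also a unit times $\prod_m\det_m^{\mathsf p(n-m)}$, where $\mathsf p$ is the partition function.

An irreducible curve contained in a countable union of curves equals one of them. So every component of $\{\det_n=0\}$ is a curve $C_{\mathbf n}$, a curve with fixed $h_1/h_2\in\mathbb Q$, or one of the two exceptional curves.

In the second case, rescale and permute so that $h_1,h_2>0$. By Lemma 5, $\det_n\ne0$ at $\kappa=Nh_3$ for $N\ge\max(n,3)$.

In the third case, $\det_n\ne0$ at the points of Lemma 6 with $N$ or $m$ a large integer. Indeed, those simple algebras have no relations in weight $n$, by [FKRW] and the second fundamental theorem of invariant theory.

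So only the $C_{\mathbf n}$ occur. For generic $h$, the map (1) from $(h:\kappa)$ is a local isomorphism. Hence $P_{\mathbf n}$ has a simple zero at $\kappa=h(\mathbf n)$, and no other $P_{\mathbf n'}$ vanishes there. The boxes of content $h(\mathbf n)$ are those of $\mathbf n+\mathbb Z\delta$. Counting zeros in (9) gives the stated exponents.

Along any other curve the algebra is generically simple, and it is freely generated by infinitely many fields. Together with [CL], this proves the last assertion. ∎

## 6. Theorem B at exceptional points

Off the curves $C_{\mathbf n}$ we have $V=\mathcal W(c,\lambda)$. Its Zhu algebra has an infinite PBW basis [DK].

Parametrize $C_{\mathbf n}$ by $(h_1:h_2)\in\mathbb P^1$. An exceptional point arises only if $\kappa=0$ or some $h_i=0$. If all $h_i\ne0$, the point is $(-1,-\frac18)$. At $h=(1,-1,0)$, finiteness of $c$ forces $\kappa\in\{0,\pm1\}$. Up to exchanging $h_1$ and $h_2$, the curve is then $\kappa=Nh_3$ or $\kappa=h_1+mh_3$, with $N,m\in\mathbb Z$. So it remains to treat
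$$\Big(N-1,\frac1{4(N-2)}\Big),\qquad(-2m,0),\qquad\Big(-1,-\frac18\Big).$$

The values $N=1$ and $m=0$ give $V=\mathbb C$. The value $N=-1$ gives $c=-2$, hence the same algebra as $m=1$. For the other points of the first two families, Section 4 gives infinitely many lowest weights:

* For $N\ge3$, use Fock modules.
* For $N\le-2$, twist the $\beta\gamma$-systems by $\theta_1,\dots,\theta_{|N|}$. The lowest weight is $-\frac12\big(\sum\theta_i^2-(\sum\theta_i)^2/|N|\big)$.
* For $m\ne0$, take the modes of $\chi_i^\pm$ in $\pm\theta+\mathbb Z$. The lowest weight is $-m\theta(1-\theta)/2$.

For the last point, take $h_3=0$, $G=1$ and $N'=1$ in (8), and let $N\to0$. With $j=\pm K/\sqrt\mu$, the limits are
$$L=\tfrac12j^2+\tau'',\qquad W^3=\tfrac13j^3+j\tau''.$$
Here $\tau''$ has central charge $-2$. Realize it as $\chi^+\chi^-$ for one pair of symplectic fermions. Let $\mathcal F$ be the free field algebra of $j,\chi^\pm$, and let $\mathcal B$ be the subalgebra generated by $L,W^3$. Twisting the fermions gives infinitely many lowest weights for $\mathcal B$. So it suffices to show that $\mathcal B$ is simple.

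The supergroup $OSp(1|2)$ acts completely reducibly on $\mathcal F$ and fixes $L$. In the free supercommutative algebra on $j_{-1},\chi^\pm_{-1}$ we have $3W^3=(2L)^{3/2}$. So $W^3$ is killed by $\mathfrak{osp}(1|2)$ and negated by the element $-1$. Write $\mathcal B=\mathcal B^+\oplus\mathcal B^-$ accordingly. Then $\mathcal B^+\subset\mathcal F^{OSp}$.

By the first fundamental theorem [LZ], $\mathcal F^{OSp}$ is generated by bilinears, one in each even weight. As in Lemma 6, the $(1)$-product with the bilinear of weight $4$ produces each of them from the previous one.

The weight $4$ part of $\mathcal F^{OSp}$ has dimension $3$. So does that of $\mathcal B^+$, because $\det_4(-1,-\frac18)\ne0$. Hence $\mathcal B^+=\mathcal F^{OSp}$, which is simple by complete reducibility.

The maximal ideal of $\mathcal B$ therefore lies in $\mathcal B^-$. Its products with $W^3$ lie in $\mathcal B^+$, so they vanish. In $\mathcal F$ this forces the ideal to be zero. ∎

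## 7. Sliding a factor

From now on $(c,\lambda)$ is ordinary. Let $I$ be the maximal ideal of $\mathcal W$. Call $\psi$ *allowed* if $o_\psi(I)=0$. Equivalently, $M(\psi)$ is a module over $\mathcal H\otimes V$. The series $1-\kappa/u$ is allowed.

For a series $\psi'=1+O(u^{-1})$, let $\ell_t^{\psi'}(x)$ be the degree zero component of
$$\exp\Big(t\sum_{n\ge1}\frac{(\operatorname{ad}f_1)^{n-1}f_0}{n!}\Big)x,\qquad f_j=f^{\psi'}[z^j].$$
On each $\mathsf E_m$ this functional has the form $\langle y,\cdot\rangle_{\psi'}$. Its definition is symmetric in $h_1,h_2,h_3$.

**Proposition 7.** *If $\psi=\psi'\psi''$ is allowed and $\ell_t^{\psi'}(R_\psi)=0$, then $\psi'(u-t)\psi''(u)$ is allowed.*

*Proof.* We first work in $F_{\mathbf u}$, with $\psi'$ coming from the first $N'$ bosons. Put $t_i=t$ for $i\le N'$ and $t_i=0$ otherwise. Let $\operatorname{ev}$ be the functional that substitutes $t_i$ for every $J_{i,-n}$ with $n>0$.

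This functional factors through the projection onto the first $N'$ bosons. By (6), that projection intertwines the $e_j$. So (7) gives
$$\operatorname{ev}(x(e)|\mathbf u\rangle)=(-h_3)^{-m}\ell_t^{\psi'}(x)\qquad(x\in\mathsf E_m).$$

Let $v\in\mathcal W$ have weight $\Delta$, and put $\Phi(z)=\sum_{m\ge0}\operatorname{ev}(v_{-m}|\mathbf u\rangle)z^m$. Regard $v$ as a differential polynomial in the $J_i$. Then $z^{-\Delta}\Phi(z)$ is its value at
$$J_i(z)=\frac{J_{i,0}}z+\frac{t_i}{1-z}.$$
Therefore $(1-z)^\Delta\Phi(z)$ is a polynomial of degree at most $\Delta$. Moreover, $\Phi(\infty)$ is the lowest eigenvalue of $v_0$ for the parameters $u_i+t_i$.

Write $v_{-m}|\mathbf u\rangle=x_{v,m}(e)|\mathbf u\rangle$, using Proposition 4(b). The coefficient of $z^\Delta$ in $(1-z)^\Delta\Phi(z)$ gives
$$o_{\psi'(u-t)\psi''(u)}(v)=\sum_{m=0}^\Delta\binom\Delta m h_3^{-m}\,\ell_t^{\psi'}(x_{v,m}).$$
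This finite identity interpolates to all $\psi',\psi''$. If $\psi$ is allowed and $v\in I$, then $x_{v,m}\in R_\psi$. So the right side vanishes. ∎

Taking $\psi''=1$ shows that every translate of an allowed series is allowed.

The next lemma is a form of the Pieri rule. It says that a slide by $h_i$ involves only one layer of boxes.

**Lemma 8.** *Let $h$ be generic and $\psi'=1-\kappa'/u$. In the expansion (4) of $\ell_{h_i}^{\psi'}$, no plane partition containing $\xi_i$ occurs.*

*Proof.* By symmetry and interpolation, we may take $i=3$ and $\kappa'=Nh_3$ with $N$ a large integer. Let $v=x(e)\mathbf 1\in\mathcal A_N$ have weight $m$.

For any $t_1,\dots,t_N$, the number $(-1)^m\operatorname{ev}(v)$ is the lowest eigenvalue of $v_0$ at $u_j=(j-1)h_3+t_j$. This eigenvalue is symmetric in the $u_j$. The choices $(t_j)=(h_3,\dots,h_3)$ and $(Nh_3,0,\dots,0)$ give the same multiset $\{u_j\}$.

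So $\ell_{h_3}^{\psi'}(x)$ depends only on the projection of $v$ to the first boson. Thus it vanishes on $R_{1-h_3/u}$. By (4), this kernel is defined by the equations $x_\Lambda=0$ for $\Lambda\not\ni\xi_3$. ∎

**Lemma 9.** *Take $h=(a,b,-p)$ and $\psi'=(u-Na)/u$ as in Lemma 2(b). Let $\psi=\psi'P/Q$, where $m$ is the only root of $P$. Suppose that $\ell_{-p}^{\psi'}(R_\psi)\ne0$. Then $x_\nu\ne0$ for some $x\in R_\psi$ and some principal ideal $\nu\subset\Pi_N$ that does not contain $\xi_3$ and whose top box has content $m$.*

*Proof.* Deform $h$. Choose a polynomial $g$ that equals $1$ on the relevant contents with nonnegative reduction, and $0$ on the others. By Lemma 8, multiplying $x$ by $\prod g(z_i)$ does not change $\ell_{h_3}(x)$. At $\varepsilon=0$, this shows that $\ell_{-p}^{\psi'}$ is a combination of the coordinates $x_\nu$ for ideals $\nu\subset\Pi_N$ with $\xi_3\notin\nu$.

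Among these ideals, choose a smallest $\nu$ such that $x_\nu\ne0$ for some $x\in R_\psi$. It is nonempty. Suppose that a removable box $\square$ has content different from $m$. Choose $g'$ so that $Pg'$ is $1$ at $h(\square)$, and $0$ at the contents of the other addable boxes of $\nu-\square$. By (2), $f^{\psi'}[Pg']x\in R_\psi$. Its coordinate at $\nu-\square$ is nonzero, contradicting minimality.

Removable boxes have distinct contents. So $\nu$ has exactly one, and its content is $m$. ∎

## 8. Theorem B at ordinary points

If $\kappa=h_i$ for some $i$, then $c=0$ and $V=\mathbb C$. Assume otherwise.

### Case 1: $\kappa\notin\mathbb Z_{\ge0}h_1+\mathbb Z_{\ge0}h_2$ for some ordering of the $h_i$

Put
$$\psi_s=\frac{u-h_3}u\cdot\frac{u+sh_1-\kappa}{u+sh_1-h_3}\qquad(s\ge0).$$
Then $\psi_0$ is allowed. Let $\psi'$ be the first factor. By (4) and Lemma 8, the deformed expansion of $\ell_{h_1}^{\psi'}$ involves only the boxes $(0,j,0)$. None of them has content $\kappa-sh_1$.

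Lemma 3 gives $\ell_{h_1}^{\psi'}(R_{\psi_s})=0$. By Proposition 7 and a translation, $\psi_{s+1}$ is allowed whenever $\psi_s$ is. Proposition 4(d) now gives infinitely many lowest weights.

### The remaining parameters

If $h$ is generic, the three monoids of Case 1 intersect only in $0$. So we may assume that
$$h=(a,b,-p),\qquad p=a+b,\qquad\kappa\in S:=\mathbb Z_{\ge0}a+\mathbb Z_{\ge0}b,$$
with $a,b$ coprime positive integers.

Suppose that $\kappa=Na$ with $N\le b$. Then $N\ge3$, because $\kappa\ne h_i,2h_i$. After relabelling the $h_i$, Lemma 5 gives $V=\mathcal W_k(\mathfrak{sl}_N)$ with $k+N=p/b$. This is condition 4. The same holds with $a$ and $b$ exchanged.

Up to that exchange, two cases remain.

### Case 2: $\kappa=Na+Mb$ with $1\le N<b$ and $M\ge1$

For $s\ge0$ put $v=Na+ps$ and
$$\psi_s=\psi'\psi'',\qquad\psi'=\frac{u-Na}u,\qquad\psi''=\frac{u-v-Mb}{u-v}.$$
Again $\psi_0$ is allowed. As in Case 1, it suffices to prove $\ell_{-p}^{\psi'}(R_{\psi_s})=0$ for all $s$. Suppose not, and take $x$ and $\nu$ from Lemma 9.

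Since $N<b$, the ideal $\nu$ is a rectangle $[0,i]\times[0,j]\times\{0\}$ with $i<N$ and $ia+jb=v+Mb$. Since $v\in S$, we have $j\ge M$. The contents of $\nu$ are distinct. Let $\mathbf r$ list them in increasing order. This is the word of a tableau of $\nu$.

Deform $h$ to $h^\varepsilon$, put $v^\varepsilon=v+\varepsilon^2$, and set
$$\psi'_\varepsilon=\frac{u-Nh^\varepsilon_1}u,\qquad\psi''_\varepsilon=\frac{u-v^\varepsilon-Mh_2^\varepsilon}{u-v^\varepsilon}.$$
Expand $\langle1_{\mathbf r},x\rangle_{\psi'_\varepsilon\psi''_\varepsilon}$ by (4). A contributing pair $(\Lambda',\Lambda'')$ has $N\xi_1\notin\Lambda'$ and $M\xi_2\notin\Lambda''$. It also has a tableau whose word reduces to $\mathbf r$.

Neither component contains $\xi_3$, because $\mathbf r$ is increasing. Also $\xi_1\notin\Lambda''$, because no content of $\nu$ is congruent to $v+a\equiv(i+1)a$ modulo $b$. So $\Lambda''$ is a row of at most $M$ boxes, and the content $v+Mb$ must occur in $\Lambda'$. Contents determine boxes in the strip $[0,N)\times\mathbb Z_{\ge0}$. Hence $(\Lambda',\Lambda'')=(\nu,\emptyset)$, and
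$$\langle1_{\mathbf r},x\rangle_{\psi'_\varepsilon\psi''_\varepsilon}=\langle1_{\mathbf r},x\rangle_{\psi'_\varepsilon}\prod_{\square\in\nu}\psi''_\varepsilon(h^\varepsilon(\square)).$$

In the product, only the numerator at $(i,j,0)$ and the denominator at $(i,j-M,0)$ vanish modulo $\varepsilon$. They are equal, so the product is a unit of $\mathcal O$.

At $\varepsilon=0$ the left side vanishes, because $x\in R_{\psi_s}$. By Lemma 1, the right side becomes a nonzero multiple of $x_\nu$. This is a contradiction.

### Case 3: $\kappa=dab$ with $d\ge2$

Put $\beta(u)=(u-ab)/u$. Then $1-\kappa/u=\prod_{r=0}^{d-1}\beta(u-rab)$.

**Step 1: $\beta^d$ is allowed.** Slide the factors $r=0,1,\dots,d-2$ in turn to the position $(d-1)ab$, in steps of $h_1=a$. At each step, the product of the other factors has $\kappa$ as its only zero. After translating the moving factor to the origin, that zero exceeds $ab$.

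Take $\mathbf n=a\xi_2$. By (4) and Lemma 8, only boxes $(0,j,k)$ with $j<a$ occur in the deformed expansion of $\ell_a^\beta$. Their contents are less than $ab$. So Lemma 3 and Proposition 7 justify every step.

**Step 2: reduction to a sign statement.** Put $\psi_j=\beta(u)\beta(u-pj)^{d-1}$ for $j\ge0$. As before, it suffices to prove $\ell_{-p}^\beta(R_{\psi_j})=0$ for all $j$. Suppose not, and take $x$ and $\nu$ from Lemma 9, with $N=b$. We may take $x$ homogeneous and real.

Identify $\Pi_b$ with $S\times\mathbb Z_{\ge0}$, where $(s,k)$ has content $s-pk$. Recall that an integer $n$ lies in $S$ if and only if $ab-p-n\notin S$. Put
$$\nu_r=S\setminus(pr+S),\qquad A=\nu_1.$$
The set $A$ has one element in each residue class modulo $p$, and it contains $0$ and $ab$. Also $\nu_{r+1}=\nu_r\sqcup(pr+A)$. The top box of $\nu$ has content $ab+pj$, so
$$\nu=\{s\in S:ab+pj-s\in S\}=\nu_{j+1}.$$

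Keep $h$ fixed, and deform $\psi_j$ to
$$\psi^\varepsilon=\beta(u)\prod_{k=1}^{d-1}\beta(u-pj-k\varepsilon)$$
over the ordered field $\mathbb R((\varepsilon))$. This function is tame on $d$ copies of $\Pi_b$, numbered $0,\dots,d-1$. Let $y=x\sum_{\mathbf r}1_{\mathbf r}$, where $\mathbf r$ runs over all orderings of the set $\nu$. By Lemma 1,
$$\sum_\Lambda\omega_\Lambda x_\Lambda^2=\langle y,x\rangle_{\psi^\varepsilon}\in\varepsilon\,\mathbb R[[\varepsilon]].\tag{10}$$
The sum runs over the $d$-tuples whose reduced contents are the elements of $\nu$, each occurring once. We claim that all these $\omega_\Lambda$ have the same sign.

Granting the claim, each term of (10) lies in $\varepsilon\mathbb R[[\varepsilon]]$. But the term of $(\nu,\emptyset,\dots,\emptyset)$ is
$$\omega_\nu x_\nu^2\prod_{k=1}^{d-1}\prod_{s\in\nu}\beta(s-pj-k\varepsilon).$$
Both $pj$ and $ab+pj$ lie in $\nu$, so the vanishing factors cancel. This term therefore has a nonzero limit, a contradiction.

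**Step 3: the tuples in (10).** Each nonempty component with index $k\ge1$ contains a box of reduced content $pj$. So there is at most one such component. Component $0$ is an ideal of $S\times\{0\}$, because no content is negative.

Suppose that component $k\ge1$ is nonempty. It has $j-r+1$ layers for some $0\le r\le j$. Its reduced contents lie in $pr+S$ and include $pr$. So component $0$ misses $pr$, and hence all of $pr+S$. It therefore equals $\nu_r$.

No layer of component $k$ contains the element $p$, since $p(j+1)\notin\nu$. So every layer lies in $A$, and by counting it equals $A$. Thus the tuples in (10) are
$$\Lambda_{r,k}:\quad\nu_r\text{ in component }0,\qquad A\times[0,j-r]\text{ in component }k,$$
for $0\le r\le j+1$. Here $\Lambda_{j+1,k}=(\nu,\emptyset,\dots,\emptyset)$ for every $k$.

**Step 4: the signs.** It suffices to compare $\Lambda_{r+1,k}$ with $\Lambda_{r,k}$ for $0\le r\le j$. Both are obtained by adding a copy of $A$ to the tuple $C$ that has $\nu_r$ in component $0$ and $A\times[0,j-r)$ in component $k$. The added contents are $pr+A$ and $pr+k\varepsilon+A$, respectively.

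The Hilbert series of $S$ is $(1-t^{ab})/\big((1-t^a)(1-t^b)\big)$. Hence, for $\Lambda=\nu_n\times[0,l)$ in a single copy of $\Pi_b$,
$$\beta_\Lambda(u)=\frac{\beta(u-pn)\,\beta(u+pl)}{\beta(u-pn+pl)}.$$
With $u'=u-k\varepsilon$, this gives
$$\psi^\varepsilon_C=\frac{\beta(u-pr)\,\beta(u+p)}{\beta(u-p(r-1))}\cdot\frac{\beta(u'-pr)\,\beta(u'-p(j+1))}{\beta(u'-p(r+1))}\prod_{k'\ne0,k}\beta(u-pj-k'\varepsilon).$$

Add the elements of $A$ in increasing order. Single out the factor $\beta(u-pr)$ when adding to component $0$, and the factor $\beta(u'-pr)$ when adding to component $k$. This factor, together with the factors $\varphi$ of the new boxes, contributes the same nonzero constant to both products of residues. Each remaining factor contributes the product of its values at the new contents. These factors are of two kinds.

* A factor centred at $pn+O(\varepsilon)$ with $n\ne r$ has a finite nonzero limit at every new content. This is because $0$ and $ab$ are the only elements of $A$ in their classes modulo $p$. The limits agree in the two computations.
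* A factor centred at $pr+O(\varepsilon)$ contributes $\prod_{s\in A}\beta(s+\theta\varepsilon)$ for some $\theta\ne0$. The factors $\theta\varepsilon$ at $s=ab$ and $s=0$ cancel. So the limit is nonzero and independent of $\theta$. Both computations have the same number of such factors.

The two products of residues therefore have the same nonzero limit. By Lemma 1, $\omega_{\Lambda_{r+1,k}}$ and $\omega_{\Lambda_{r,k}}$ have the same sign. This proves the claim, and completes the proof of Theorem B. ∎
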